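\documentclass{amsart}

\usepackage{amssymb,mathtools,thmtools,thm-restate,hyperref,enumitem}
\usepackage[utf8]{inputenc}
\usepackage[nameinlink,nosort]{cleveref}
\usepackage[margin=1.3in]{geometry}

\let\cref\Cref
\crefname{prop}{Proposition}{Propositions}
\crefname{thm}{Theorem}{Theorems}
\crefname{lem}{Lemma}{Lemmas}
\crefname{cor}{Corollary}{Corollaries}
\hypersetup{colorlinks={true},linkcolor={black},citecolor={black},urlcolor={black}}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\top}{\operatorname{top}}
\newcommand{\cell}{\operatorname{cell}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}

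\begin{document}

\title[Homotopy ribbon concordance and freely slice links]
{Homotopy ribbon concordance, freely slice links,\\ and a normal form for locally flat surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two knots are topologically concordant if and only if a third knot is homotopy ribbon concordant to both, answering a question of Friedl, Kitayama, Lewark, Nagel and Powell.
Moreover, the homotopy slice-ribbon conjecture holds stably: every topologically slice knot becomes homotopy ribbon after connected sum with a ribbon knot.
We also give a partial order, intermediate between ribbon concordance and homotopy ribbon concordance, under which every topological concordance class is a directed set.
The proofs rest on a substitute for Morse theory: every locally flat surface in a smooth $4$-manifold can be made smooth outside a ball, which it meets in discs whose complement has free fundamental group.
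\end{abstract}

\maketitle

\section{Introduction}

We study how much of topological knot concordance is accounted for by homotopy ribbon concordance.
By Morse theory, a smooth concordance can be cut along an intermediate knot into two ribbon concordances.
That argument is not available for a locally flat concordance, whose exterior in general has no handle decomposition.
In this paper we show that its conclusion survives, provided that one of the two halves is allowed to be homotopy ribbon.

All manifolds and links are oriented, and topological submanifolds are locally flat.
A \emph{cobordism} from a link $J$ to a link $K$ is a compact surface $C$, properly embedded in $S^3\times[0,1]$, with boundary $-J\times\{0\}\cup K\times\{1\}$.
Two cobordisms are \emph{equivalent} if they differ by a homeomorphism of $S^3\times[0,1]$ that fixes the boundary.
We write $X_J$, $X_K$, $X_C$ for the exteriors, $\pi_J$, $\pi_K$, $\pi_C$ for their fundamental groups, and $\iota_J\colon\pi_J\to\pi_C$, $\iota_K\colon\pi_K\to\pi_C$ for the maps induced by inclusion.

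A smooth concordance from $J$ to $K$ is a \emph{ribbon concordance} if the height function on it is Morse and has no local minima.
Gordon~\cite{Go81} showed that in this case $\iota_J$ is surjective and $\iota_K$ is injective.
Following Friedl, Kitayama, Lewark, Nagel and Powell~\cite{FKLNP}, we call any locally flat concordance with these two properties a \emph{homotopy ribbon concordance}, and we write $J\geq_{\top}K$ when one exists.
The knots that are homotopy ribbon concordant to the unknot are the \emph{homotopy ribbon knots}.
The \emph{homotopy slice-ribbon conjecture}, which goes back to Casson and Gordon~\cite{CG83}, asserts that these are all of the topologically slice knots.

In \cite[Question~1.6]{FKLNP} it is asked whether any two topologically concordant knots have a common upper bound for $\geq_{\top}$, and it is noted there that this would follow from the homotopy slice-ribbon conjecture.
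We prove it unconditionally.

To state the result, call a collection of disjoint slice discs in $D^4$ for a link $\Lambda$ \emph{free} if the fundamental group of its exterior is freely generated by meridians of $\Lambda$, one for each component.
If such discs exist, then $\Lambda$ is \emph{freely slice}.
A \emph{fusion} of a link with $n$ components is a knot obtained from it by $n-1$ band moves, and $\sqcup$ denotes split union.

\begin{restatable}{thm}{thmmain}\label{thm_main}
For knots $J$ and $K$, the following are equivalent.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $J$ and $K$ are topologically concordant.
\item There is a knot $L$ with $L\geq_{\top}J$ and $L\geq_{\top}K$.
\item There is a ribbon knot $R$ with $K\# R\geq_{\top}J$.
\item $K$ is smoothly concordant to a fusion of $J\sqcup\Lambda$, for some freely slice link $\Lambda$.
\end{enumerate}
\end{restatable}

Casson observed that a knot $K$ is smoothly slice if and only if $K\#R$ is ribbon for some ribbon knot $R$; see~\cite{Liv05}.
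We obtain the topological counterpart, in every genus.
A surface in $D^4$ is called \emph{homotopy ribbon} if the group of its boundary surjects onto the fundamental group of its exterior.

\begin{restatable}{cor}{corstable}\label{cor_stable}
If a knot $K$ bounds a connected locally flat surface of genus $g$ in $D^4$, then there is a ribbon knot $R$ such that $K\#R$ bounds a homotopy ribbon surface of genus~$g$.
In particular, every topologically slice knot is smoothly concordant to a homotopy ribbon knot.
\end{restatable}

Thus no smooth concordance invariant can disprove the homotopy slice-ribbon conjecture.
Neither can any additive invariant with values in an abelian group.

Item (iv) of \cref{thm_main} says that freely slice links account for the entire difference between smooth and topological concordance.
Here it is essential to allow links.
A freely slice knot has trivial Alexander polynomial, and a fusion of a split union of knots is smoothly concordant to their connected sum~\cite{Miy98}.
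However, Hedden, Livingston and Ruberman~\cite{HLR12} found topologically slice knots that are not smoothly concordant to any knot with trivial Alexander polynomial.

We deduce \cref{thm_main} from a normal form that applies to a given surface.
Suppose that a link $L$ is obtained by band moves from $J\sqcup\Lambda$, where $\Lambda$ is freely slice.
The trace of the band moves, capped off with free discs for $\Lambda$, is a cobordism from $L$ to $J$.
We call it a \emph{free band cobordism}.

\begin{restatable}{thm}{thmnormal}\label{thm_normal}
Let $C$ be a locally flat cobordism from a possibly empty link $J$ to a link $K$, such that every component of $C$ meets $K$.
Then there are a link $L$, a free band cobordism $C_J$ from $L$ to $J$, and a ribbon concordance $C_K$ from $L$ to $K$, such that $C$ is equivalent to $C_J$ turned upside down, followed by $C_K$.
\end{restatable}

Next we turn to order relations.
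Agol~\cite{Ago22} proved Gordon's conjecture that ribbon concordance is a partial order, and much has been learned about this order since; see for instance \cite{AR26,BHS26}.
The corresponding conjecture for $\geq_{\top}$, stated in~\cite{FKLNP}, is not settled here.
We show instead that a smaller relation is a partial order and is still large enough to generate topological concordance.

Call a cobordism $C$ from $J$ to $K$ \emph{cellular} if $X_C$ is homotopy equivalent, relative to $X_K$, to a space obtained from $X_K$ by attaching finitely many $1$-cells and $2$-cells.
Write $J\geq_{\cell}K$ if there is a cellular concordance from $J$ to $K$.
The strongly homotopy-ribbon concordances of Miller and Zemke~\cite{MZ21} are defined in the same way with handles in place of cells, which forces the exterior to be smoothable.

\begin{restatable}{thm}{thmorder}\label{thm_order}
The relation $\geq_{\cell}$ is a partial order on the set of isotopy classes of knots.
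It is implied by ribbon concordance, and it implies $\geq_{\top}$.
Finitely many knots have a common upper bound for $\geq_{\cell}$ if and only if they lie in one topological concordance class.
\end{restatable}

The first two sentences of \cref{thm_order} follow from the arguments of Gordon and Agol.
The new content is the last one.
All of the above is derived from the following smoothing theorem.

\begin{restatable}{thm}{thmsmoothing}\label{thm_smoothing}
Let $W$ be a compact connected smooth $4$-manifold, and let $C\subset W$ be a compact, properly embedded, locally flat surface whose boundary is a smooth link.
Then there are a homeomorphism $f$ of $W$ fixing $\partial W$, and a smooth $4$-ball $B\subset\Int W$, such that $f(C)$ meets $W\setminus\Int B$ in a smooth properly embedded surface, and meets $B$ in a free collection of discs.
\end{restatable}

The same method applies to $4$-manifolds themselves, and supplies a handle decomposition in which only the $1$-skeleton is nonstandard.

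\begin{restatable}{thm}{thmmanifold}\label{thm_manifold}
Every compact connected topological $4$-manifold $X$ contains in its interior a compact $4$-dimensional submanifold $Z$, homotopy equivalent to a wedge of circles, such that $X\setminus\Int Z$ is smoothable.
\end{restatable}

This gives an analogue of \cref{thm_normal} for homology cobordisms of $3$-manifolds, \cref{cor_cobordism}.

Let us outline the proof of \cref{thm_smoothing}.
By work of Quinn~\cite{Q82}, a connected surface can be made smooth away from a single disc $D$, and a topological $2$-handle $H$ with core $D$ can be positioned so that a standardly embedded Casson tower $T\subset H$ is smooth.
The tower is the complement in $H$ of a collection of discs $\Delta$, which $D$ intersects.
Freedman's theorem on Whitehead doubles of boundary links~\cite{Fr85} provides other discs $\Delta'$ with the same boundary, such that $D\cup\Delta'$ is a free collection.
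We transport the smooth structure from a neighborhood of $\Delta$ to a neighborhood of $\Delta'$.
The nonsmooth part of the surface then lies in a region that has taken the place of~$T$.
Since $T$ is a smooth $1$-handlebody, general position allows us to enlarge this region to a ball.

The tools in this outline are classical.
Finding Casson towers inside topological $2$-handles is due to Quinn~\cite{Q82}, see also Gompf~\cite{Gom05}.
The idea of trading towers for slice disc exteriors of the associated links is due to Casson~\cite{Ca86}, and it underlies the surgery theorems of \cite{FQ90,FT95}.
That towers of height four contain flat discs was shown by Cha and Powell~\cite{CP16}.
What we add is that the trade can be made without changing the surface, and that the resulting control on the complement is enough to run the Morse theoretic argument.

Two questions remain.
An affirmative answer to the first would, by \cref{thm_order}, prove that $\geq_{\top}$ is a partial order.

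\begin{q}
Does $J\geq_{\top}K$ imply $J\geq_{\cell}K$?
\end{q}

By \cref{cor_stable}, the second is equivalent to the homotopy slice-ribbon conjecture.

\begin{q}
If $R$ is ribbon and $K\#R$ is homotopy ribbon, is $K$ homotopy ribbon?
\end{q}

\cref{sec_free} treats freely slice links and the links associated with Casson towers.
In \cref{sec_smoothing} we prove \cref{thm_smoothing}.
\cref{sec_cellular} establishes the properties of cellular concordances.
\cref{sec_proof} contains the proofs of \cref{thm_normal,thm_main,thm_order,cor_stable}, and \cref{sec_manifolds} deals with $4$-manifolds and homology cobordisms.

\section{Freely slice links and Casson towers}\label{sec_free}

We use without further comment that locally flat surfaces in $4$-manifolds have normal bundles \cite[Section~9.3]{FQ90}.
An open tubular neighborhood is denoted by $\nu$.
Parallel copies and Whitehead doubles are always untwisted, and clasps may have either sign.
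The Whitehead double of a link is obtained by doubling every component.

\subsection{Free collections of discs}

The following lemma is well known.

\begin{lem}\label{lem_wedge}
The exterior $Z$ of a free collection of discs in $D^4$ is homotopy equivalent to a wedge of circles.
\end{lem}

\begin{proof}
Let $F=\pi_1(Z)$.
The boundary $\partial Z$ is connected and $\pi_1(\partial Z)\to F$ is surjective.
So the homology and cohomology of $(Z,\partial Z)$ vanish in degrees at most one, for all coefficient modules.
By duality, those of $Z$ vanish in degrees at least three.
Hence the chain complex of the universal cover is chain homotopy equivalent to a complex $P_2\to P_1\to P_0$ of finitely generated projective $\Z F$-modules.

This complex is exact at $P_1$, and $F$ has cohomological dimension at most one.
Therefore the images of both differentials are projective, and $\pi_2(Z)$ splits off $P_2$.
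It follows that $\pi_2(Z)\otimes_{\Z F}\Z\cong H_2(Z;\Z)$, which is zero by Alexander duality.
Finitely generated projective $\Z F$-modules are free~\cite{Ba64}, so $\pi_2(Z)=0$.
Thus the universal cover of $Z$ is contractible.
\end{proof}

\begin{lem}\label{lem_sum}
A connected sum of two freely slice links, formed along one component of each, is freely slice.
\end{lem}

\begin{proof}
Take the boundary connected sum of the two pairs consisting of $D^4$ and the free discs.
The new exterior is the union of the two old ones along a solid torus, whose core is a meridian $\mu$ of the summed component.
Conjugating the two bases of meridians, we may assume that each contains $\mu$.
By the Seifert-van Kampen theorem, their union is a basis of the new group.
\end{proof}

We need two theorems from topological surgery.
The first is due to Freedman~\cite{Fr85}; see \cite{FT95,CKP20} for generalizations.

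\begin{thm}\label{thm_freedman}
Every Whitehead double of a boundary link is freely slice.
\end{thm}

The second is the version for discs of the unknotting theorem \cite[Theorem~11.7A]{FQ90}; see~\cite{CoP21}.

\begin{thm}\label{thm_unknot}
Let $D'\subset D^4$ be a slice disc for the unknot with $\pi_1(D^4\setminus D')\cong\Z$.
Then a homeomorphism of $D^4$ that fixes the boundary takes $D'$ to the standard disc.
\end{thm}

\subsection{Standard towers}\label{subsec_towers}

Let $H=D^2\times D^2$ be a $2$-handle, with core $D=D^2\times\{0\}$ and attaching circle $c=\partial D$.
Let $\Lambda_0=\{0\}\times\partial D^2$ be the belt circle.
Given $\Lambda_{n}$, form $\Lambda_{n+1}$ by replacing each component by one or more parallel copies, and then taking a Whitehead double of the result.
We call $c\cup\Lambda_n\subset\partial H$ a \emph{tower link of height $n$}.

The link $\Lambda_n$ is an unlink.
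Let $\Delta_n\subset H$ be the standard discs that it bounds.
We call
\[
T_n=H\setminus\nu\Delta_n
\]
a \emph{standard tower of height $n$}.
This is the usual picture of a Casson tower inside a $2$-handle; see \cite[Lecture~II]{Ca86} and \cite[Section~2]{Fr82}.
We recall its properties from these sources.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} $T_1$ is a regular neighborhood of the immersed disc obtained from $D$ by inserting one local kink, of the appropriate sign, for each component of $\Lambda_1$.
\item\label{T2} The closure of $H\setminus T_n$ consists of $2$-handles attached to $T_n$, with cocores $\Delta_n$. The union of $T_n$ with a standard tower of height one in each of these is a standard tower of height $n+1$.
\item\label{T3} $T_n$ is a boundary connected sum of copies of $S^1\times D^3$. It has a Kirby diagram in which $\Lambda_n$ is a dotted unlink, and the attaching circles of the $2$-handles in \ref{T2} are small meridians of the dotted circles.
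\end{enumerate}

\begin{lem}\label{lem_towerlink}
Every tower link of height four is freely slice.
\end{lem}

\begin{proof}
Consider a tower link $c\cup\Lambda_n$ with $n\geq2$.
The components of $\Lambda_1$ lie in neighborhoods of disjoint meridians of $c$.
So $c\cup\Lambda_n$ is a connected sum, along $c$, of tower links for which $\Lambda_1$ is a single circle $w$.

In such a summand, $c\cup w$ is a Whitehead link.
Its components can be interchanged by an isotopy, so $c$ is a Whitehead double of a meridian $c'$ of $w$.
With $w$ in the role of the belt circle, $c'\cup\Lambda_{n-1}$ is a tower link of height $n-2$.
Hence each summand is obtained from a tower link of height $n-2$ by taking parallel copies of some components, and then a Whitehead double.

Every Whitehead double is a boundary link, and boundary links are closed under connected sums and under taking parallel copies.
The case $n=2$ thus shows that tower links of height two are boundary links.
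The case $n=4$ then shows that a tower link of height four is a connected sum of Whitehead doubles of boundary links.
Now apply \cref{thm_freedman,lem_sum}.
\end{proof}

The next proposition exchanges a tower for a region that contains the core, without changing what lies outside.

\begin{prop}\label{prop_exchange}
Let $T=H\setminus\nu\Delta$ be a standard tower of height four, and let $\Lambda=\partial\Delta$.
Then $\Lambda$ bounds disjoint locally flat discs $\Delta'\subset H\setminus D$ such that, with $T'=H\setminus\nu\Delta'$, the following hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The collections $D\cup\Delta'$ and $\Delta'$ are free.
\item We have $T\cap\partial H=T'\cap\partial H$, and the identity of $\partial H$ extends to a homeomorphism
\[
\partial H\cup\ol{H\setminus T}\to\partial H\cup\ol{H\setminus T'}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
By \cref{lem_towerlink}, the link $c\cup\Lambda$ bounds a free collection $D'\cup\Delta'$ in $H\cong D^4$, with $\partial D'=c$.
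Forgetting a disc kills the corresponding meridian, so every subcollection is free.
In particular $\pi_1(H\setminus D')\cong\Z$.
After applying the homeomorphism of \cref{thm_unknot} to all of the discs, we have $D'=D$.
This proves (i).

Choose tubular neighborhoods of $\Delta$ and $\Delta'$ that restrict to the same tubular neighborhood of $\Lambda$, with that of $\Delta'$ disjoint from $D$.
Both are products, and both induce the zero framing on~$\Lambda$.
So their trivializations can be chosen to agree over $\Lambda$, which gives (ii).
\end{proof}

\section{Smoothing a surface outside a ball}\label{sec_smoothing}

We call a topological embedding between smooth $4$-manifolds \emph{smooth near} a subset if it is a local diffeomorphism on a neighborhood of that subset.

\subsection{Smoothing a tower}

We rely on Quinn's handle straightening theorem \cite[Theorem~2.2.2]{Q82}, in the form of \cite[Theorem~8.1A]{FQ90}.

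\begin{thm}\label{thm_quinn}
Let $h\colon U\to W$ be an open topological embedding of smooth $4$-manifolds.
Let $P\subset Q\subset U$ be compact smooth subpolyhedra, such that $Q\setminus P$ consists of cells of dimension at most two in the interior of $U$.
Suppose that $h$ is smooth near $P$.
Then, after finger moves among the $2$-cells of $Q\setminus P$, there is a compactly supported isotopy of $h$, fixed near $P$, to an embedding that is smooth near $Q$.
The finger moves and the isotopy take place in any prescribed neighborhood of $Q\setminus P$.
\end{thm}

Note that a compactly supported isotopy of $h$ is covered by an ambient isotopy of $W$.
The following consequence is Quinn's; compare \cite[Proposition~2.2.4]{Q82} and \cite[Section~5]{Gom05}.
We include the argument because we need to know that the tower is standardly embedded.

\begin{lem}\label{lem_tower}
Let $h\colon U\to W$ be an open topological embedding that is smooth near a compact smooth subpolyhedron $P$.
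Let $H\subset\Int U$ be a smoothly embedded $2$-handle that meets $P$ either in its attaching circle or in its attaching region $\partial D^2\times D^2$.
Then for every $n\geq1$, there is an isotopy of $h$, fixed on $P$ and supported near $H$, after which $h$ is smooth near $P\cup T_n$ for some standard tower $T_n\subset H$ of height $n$.
\end{lem}

\begin{proof}
By \cref{thm_quinn}, we may assume that $h$ is smooth near $P\cup D_1$, where $D_1$ is obtained from the core $D$ by finger moves inside $H$.
We may assume that there is at least one finger move.

Up to isotopy, finger moves are determined by their guiding arcs, and homotopic arcs in a $4$-manifold are isotopic.
The group $\pi_1(H\setminus D)$ is generated by a meridian, which can be absorbed by rotating an endpoint of an arc around $D$.
Thus all the finger moves are trivial.
So $D_1$ is smoothly isotopic to the disc obtained from $D$ by inserting local kinks, in pairs of opposite sign.
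By \ref{T1}, a smooth isotopy of $U$, fixed on $P$ and supported near $H$, carries some standard tower $T_1$ into the neighborhood of $P\cup D_1$ on which $h$ is smooth.
Precomposing with this isotopy makes $h$ smooth near $P\cup T_1$.

Now repeat the argument for each of the $2$-handles that make up the closure of $H\setminus T_1$, with $P\cup T_1$ in place of $P$.
By \ref{T2}, the lemma follows after $n$ rounds.
\end{proof}

\subsection{Proof of the smoothing theorem}

We repeat the statement.

\thmsmoothing*

\begin{proof}
We first confine the nonsmooth part of $C$ to a replacement for a $1$-handlebody, and then enlarge that to a ball.

\smallskip
\emph{Step 1: smooth towers.}
Let $U$ be the total space of the normal bundle of $C$.
We view it as a smooth vector bundle over a smooth surface, and identify $C$ with the zero section.
Let $h\colon U\to W$ be the inclusion.
After an isotopy that fixes $\partial C$, we may assume that $h$ is smooth near $\partial C$.

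Choose one disc $D_i$ in the interior of each component of $C$, and let $P=C\setminus\bigcup_i\Int D_i$.
The surface $P$ collapses to the union of $\partial C$ and a $1$-complex.
By \cref{thm_quinn}, we can make $h$ smooth near that union.
Precomposing with a smooth isotopy, we can make it smooth near all of $P$.

Let $H_i\subset U$ be the unit disc bundle over $D_i$, a $2$-handle with core $D_i$.
By \cref{lem_tower}, we may assume that $h$ is also smooth near a standard tower $T_i\subset H_i$ of height four, for every $i$.
So far the surface $h(C)$ has only been changed by an ambient isotopy.

\smallskip
\emph{Step 2: exchanging the towers.}
Put
\[
W_0=W\setminus\bigcup_i\Int h(T_i).
\]
After rounding corners, this is a smooth manifold in which $h(P)$ is a smooth properly embedded surface.
Let $T_i'\subset H_i$ be given by \cref{prop_exchange}.
Part (ii) of that proposition gives a homeomorphism
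\[
W_0\to W\setminus\bigcup_i\Int h(T_i'),
\]
which is the identity outside the interiors of the $h(H_i)$, and in particular on $h(P)$.
Consequently there is a homeomorphism of pairs, equal to the identity on $\partial W$,
\begin{equation}\label{eq_exchange}
\bigl(W,\,h(C)\bigr)\cong\Bigl(W_0\cup\bigcup_iT_i',\ h(P)\cup\bigcup_iD_i\Bigr).
\end{equation}
Here $T'_i$ is glued to $W_0$ by the identification of $\partial T_i$ and $\partial T_i'$ with zero surgery on the same link.

\smallskip
\emph{Step 3: a smooth ball around the towers.}
Connect the $h(T_i)$ in a tree by smooth $1$-handles in $W_0\setminus h(P)$.
Let $N\subset W$ be the result, and let $m_1,\dots,m_k\subset\partial N$ be the meridians of the dotted circles in \ref{T3}.
These curves are disjoint from $h(P)$.
Attaching $2$-handles to $N$ along the $m_j$, with any framings, yields a $4$-ball.

We claim that for some choice of framings, the inclusion of $N$ in $W$ extends to a smooth embedding of this ball.
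Indeed, $N$ is a regular neighborhood of a wedge of circles.
The wedge is null-homotopic in $W$, because each $h(T_i)$ lies in the contractible set $h(H_i)$.
Homotopic graphs in a $4$-manifold are isotopic.
So a null-homotopic, orientation preserving embedding of $N$ is determined up to isotopy by the normal framings of the circles, and there are at most two for each circle.
Changing the framing of the $j$th $2$-handle by one changes the normal framing of the $j$th circle.
Thus every such embedding extends over one of these balls, as claimed.

We obtain a smooth ball
\[
B=N\cup(\text{$2$-handles along }m_1,\dots,m_k)\subset\Int W.
\]
Make the cores of the $2$-handles transverse to $h(P)$, and make the handles thin.
Then $h(P)$ meets the $j$th handle in some number $n_j\geq0$ of parallel copies of its cocore, and $h(P)\setminus\Int B$ is a smooth properly embedded surface.

\smallskip
\emph{Step 4: the surface inside the ball.}
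On the right hand side of \eqref{eq_exchange}, consider
\[
B'=(B\cap W_0)\cup\bigcup_iT_i'.
\]
It is obtained from the boundary connected sum $N'$ of the $T_i'$ by attaching $2$-handles along the $m_j$.
By \cref{prop_exchange}(i) and \cref{lem_wedge}, $N'$ is homotopy equivalent to a wedge of circles, and the $m_j$ represent a basis of its fundamental group.
Hence $B'$ is contractible.
Its boundary is $\partial B\cong S^3$.
By Freedman's solution of the Poincar\'e conjecture~\cite{Fr82} and the Alexander trick, the identity of $\partial B$ extends to a homeomorphism $B'\to B$.
Together with \eqref{eq_exchange} and the isotopy of Step~1, this defines $f$.

The surface meets $B'$ in the discs $D_i$ and the copies of the cocores.
It remains to see that this collection is free.
By \cref{prop_exchange}(i), the group of $N'\setminus\bigcup_i\nu D_i$ has a basis consisting of meridians of the circles $\partial D_i$ and of the curves $m_j$, based by paths in $\partial N'$.
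By general position, these paths can be chosen to avoid the attaching regions of the $2$-handles until they reach their endpoints.

The exterior of the $n_j$ cocores in the $j$th handle is $\Sigma_j\times D^2$, where $\Sigma_j$ is a disc with $n_j$ holes.
It is attached along the outer boundary component of $\Sigma_j$, which is identified with $m_j$.
By the Seifert-van Kampen theorem, attaching it removes $m_j$ from the basis, and adds the meridians of the $n_j$ cocores.
So the exterior of the surface in $B'$ has fundamental group freely generated by meridians of the boundary link.
\end{proof}

\section{Cellular concordances}\label{sec_cellular}

In this section we show that free band cobordisms are cellular, that cellular concordances are homotopy ribbon, and that they define a partial order.

\subsection{Fundamental groups}

Recall that as the height function on a smooth surface in $S^3\times[0,1]$ passes a local minimum or a saddle, the exterior gains a $1$-handle or a $2$-handle respectively \cite[Proposition~6.2.1]{GS99}.

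\begin{lem}\label{lem_band}
A free band cobordism $C$ from $L$ to $J$ is cellular, and $\iota_L\colon\pi_L\to\pi_C$ is surjective.
In particular, ribbon concordances are cellular.
\end{lem}

\begin{proof}
Let $Z$ be the exterior of the free discs for $\Lambda$, and let $V$ be the exterior of the trace of the band moves.
Then $X_C$ is the union of $V$ and the boundary connected sum $(X_J\times[0,1])\,\natural\,Z$, glued along $X_{J\sqcup\Lambda}$.
The manifold $V$ is built from a collar of either end by attaching $2$-handles.
Starting from the end $X_{J\sqcup\Lambda}$ and using \cref{lem_wedge}, we see that $C$ is cellular.

Starting from the other end, we see that $\pi_L$ surjects onto $\pi_1(V)$.
Moreover, $\pi_{J\sqcup\Lambda}$ surjects onto $\pi_J*\pi_1(Z)$.
Hence $\pi_1(V)$ surjects onto $\pi_C$.

A ribbon concordance is the special case in which $\Lambda$ is an unlink, capped with its standard discs.
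\end{proof}

\begin{lem}\label{lem_compose}
The composition of cellular cobordisms from $I$ to $J$ and from $J$ to $K$ is cellular.
\end{lem}

\begin{proof}
Up to homotopy equivalence relative to $X_K$, the exterior of the composition is obtained from that of the second cobordism by attaching the cells of the first.
These have dimension one and two.
\end{proof}

The next lemma is Gordon's argument \cite[Lemma~3.1]{Go81}, with duality replacing the inversion of a handle decomposition.
It uses the theorem of Gerstenhaber and Rothaus~\cite{GR62}: a system of $m$ equations in $m$ unknowns, with coefficients in $U(n)$, has a solution in $U(n)$ if its matrix of exponent sums is nonsingular.

\begin{lem}\label{lem_hr}
Let $C$ be a cellular concordance from a knot $J$ to a knot $K$.
Then every representation $\pi_K\to U(n)$ extends over $\pi_C$, and $C$ is a homotopy ribbon concordance.
\end{lem}

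\begin{proof}
We have $H_*(X_C,X_K;\Z)=0$.
So there are equally many $1$-cells and $2$-cells, and the cellular boundary matrix is invertible.
Thus $\pi_C$ is obtained from $\pi_K$ by adding $m$ generators and $m$ relations with a nonsingular matrix of exponent sums.
By \cite{GR62}, unitary representations extend.
Knot groups are residually finite~\cite{He87}, so such representations separate the elements of $\pi_K$, and $\iota_K$ is injective.

The boundary of $X_C$ is the union of $X_K$ and a collared copy of $X_J$.
By Poincar\'e-Lefschetz duality,
\[
H_1(X_C,X_J;\Z\pi_C)\cong H^3(X_C,X_K;\Z\pi_C)=0.
\]
So the preimage of $X_J$ in the universal cover of $X_C$ is connected, which means that $\iota_J$ is surjective.
\end{proof}

\subsection{Antisymmetry}

Given \cref{lem_hr}, the proof of the following proposition is that of Agol~\cite{Ago22}.

\begin{prop}\label{prop_antisymmetry}
If $J\geq_{\cell}K$ and $K\geq_{\cell}J$, then $J$ and $K$ are isotopic.
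\end{prop}

\begin{proof}
Let $C_1$ and $C_2$ be the two concordances.
Their composition $C$ is a cellular concordance from $J$ to $J$.
Write $\iota_0,\iota_1\colon\pi_J\to\pi_C$ for the maps given by its two ends, so that $\iota_0$ is surjective.

Fix $n$, and let $Y_0$ be the real algebraic set $\Hom(\pi_J,U(n))$.
The representations that factor through $\iota_0$ form a Zariski closed subset $Y_1\subset Y_0$, which we identify with $\Hom(\pi_C,U(n))$.
Precomposition with $\iota_1$ is a polynomial map $\varphi\colon Y_1\to Y_0$, and it is surjective by \cref{lem_hr}.
Define $Y_{k+1}=\varphi^{-1}(Y_k)$.
These sets are Zariski closed and decreasing, so $Y_{k+1}=Y_k$ for some $k$.
Since $\varphi(Y_{j+1})=Y_j$ for all $j$, it follows that $Y_1=Y_0$.

Thus every unitary representation of $\pi_J$ kills the kernel of $\iota_0$.
By residual finiteness, $\iota_0$ is injective.
It factors through $\pi_{C_1}$, so the surjection $\pi_J\to\pi_{C_1}$ is an isomorphism.
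We obtain an injection
\[
\pi_K\to\pi_{C_1}\cong\pi_J
\]
that takes the oriented meridian and longitude of $K$ to those of $J$.

If $K$ is trivial, then the longitude of $J$ is null-homotopic, and $J$ is trivial too.
Otherwise, by Waldhausen's theorem \cite[Theorem~6.1]{Wa68}, the injection is induced by a covering map $X_K\to X_J$.
This map has degree one on the boundary, so it is a homeomorphism.
It preserves oriented meridians and longitudes, and hence $J$ and $K$ are isotopic.
\end{proof}

\section{Proofs of the theorems on concordance}\label{sec_proof}

We begin with the normal form.

\thmnormal*

\begin{proof}
By \cref{thm_smoothing}, we may assume that $C$ is smooth outside a smooth ball $B$, which it meets in a free collection of discs.
After an isotopy, $C$ is also a product near the boundary of $S^3\times[0,1]$.
Join $B$ to $S^3\times\{0\}$ by a smooth arc that misses $C$.
Let $A$ be the union of $B$, a thin neighborhood of the arc, and a thin collar of $S^3\times\{0\}$.
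Then $A$ is smoothly isotopic to a collar, so we may assume that $A=S^3\times[0,\frac12]$.

The part of $C$ in $A$ is the split union of $J\times[0,\frac12]$ and free discs for a link $\Lambda$.
The rest is a smooth cobordism $F\subset S^3\times[\frac12,1]$ from $J\sqcup\Lambda$ to $K$.
It is obtained from $C$ by removing a collar of $J$ and some interior discs, so each of its components meets $K$.

By embedded Morse theory \cite{KSS82,BP16}, we can isotope $F$ so that its local minima come first, then all of its saddles, in the form of disjoint bands in a single level, and finally its local maxima.
Just above the level of the bands we see a split link $K\sqcup O$, where $O$ is the unlink created by the maxima.

Form the graph that has a vertex for each component of $K\sqcup O$ and an edge for each band.
Its components correspond to those of $F$.
Hence it has a spanning forest in which every tree contains exactly one component of $K$.
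Raise the bands in this forest slightly, and let $L$ be the link in a level between these bands and the remaining ones.

Each component of the surface above $L$ is a collar of a component of $K$, with discs attached to it by a tree of bands.
So this surface is a ribbon concordance $C_K$ from $L$ to $K$.

Below $L$ we have the product on $J$, the free discs for $\Lambda$, the local minima of $F$, and the remaining bands.
The minima are standard discs for an unlink $O'$ that is split from $J\sqcup\Lambda$.
Together with the discs for $\Lambda$, they form a free collection for $\Lambda\sqcup O'$.
Turned upside down, the part of $C$ below $L$ is therefore a free band cobordism $C_J$ from $L$ to $J$.
\end{proof}

Now we can answer the question from \cite{FKLNP}.

\thmmain*

\begin{proof}
Each of (ii), (iii) and (iv) provides a topological concordance, so implies (i).

Assume (i), and apply \cref{thm_normal} to a concordance from $J$ to $K$.
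Since $C_K$ is an annulus, $L$ is a knot and $C_J$ is an annulus as well.
By \cref{lem_band}, we have $L\geq_{\cell}J$ and $L\geq_{\cell}K$.
So (ii) follows from \cref{lem_hr}.
As $C_J$ has Euler characteristic zero, it has as many bands as discs.
Thus $L$ is a fusion of $J$ and a freely slice link, which gives~(iv).

For (iii), put
\[
R=L\#-K.
\]
This knot is ribbon concordant to the ribbon knot $K\#-K$, so it is ribbon.
Furthermore, $K\#R=L\#(K\#-K)$ is ribbon concordant to $L$.
By \cref{lem_band,lem_compose}, we have $K\#R\geq_{\cell}J$, and \cref{lem_hr} gives $K\#R\geq_{\top}J$.
\end{proof}

\begin{proof}[Proof of \cref{cor_stable}]
Remove from $D^4$ a small ball that misses the surface.
This gives a cobordism from the empty link to $K$.
By \cref{thm_normal,lem_band}, there is a knot $L$ that is ribbon concordant to $K$ and bounds a homotopy ribbon surface of genus $g$.
As in the previous proof, $R=L\#-K$ is ribbon, and there is a ribbon concordance from $K\#R$ to $L$.
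Glue this concordance to the surface for $L$.
By the Seifert-van Kampen theorem, the group of $K\#R$ surjects onto the fundamental group of the exterior of the result.
\end{proof}

\begin{proof}[Proof of \cref{thm_order}]
Product concordances are cellular, so the relation is reflexive.
It is transitive by \cref{lem_compose}, and antisymmetric by \cref{prop_antisymmetry}.
The two implications are \cref{lem_band,lem_hr}.

Knots with a common upper bound are topologically concordant.
Conversely, the proof of \cref{thm_main} gives a common upper bound for $\geq_{\cell}$ for any two concordant knots.
That bound lies in the same concordance class, so the case of finitely many knots follows by induction and transitivity.
\end{proof}

\begin{rem}
The proof of \cref{thm_main} gives more than (ii), since one of the two concordances is smooth, and we may choose which.
They cannot both be smooth unless $J$ and $K$ are smoothly concordant.
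\end{rem}

\section{Topological \texorpdfstring{$4$}{4}-manifolds and homology cobordisms}\label{sec_manifolds}

Finally we apply the exchange of towers to $2$-handles that are to be removed from a smooth manifold.

\thmmanifold*

\begin{proof}
By sum-stable smoothing \cite[Section~8.6]{FQ90}, a compact connected $4$-manifold with vanishing Kirby-Siebenmann invariant becomes smoothable after connected sum with sufficiently many copies of $S^2\times S^2$.
So there is a closed manifold $Y$ such that $W=X\#Y$ is smoothable, where $Y$ is a connected sum of copies of $S^2\times S^2$ and at most one copy of the $E_8$-manifold.
Fix a smooth structure on $W$.

We can write $Y=Q\cup\Theta$, where $Q$ is the union of a $0$-handle $P$ and $2$-handles $H_i$, and $\Theta$ is contractible~\cite{Fr82}.
Form the connected sum with $X$ in the interior of $\Theta$.
Let $U$ be $Q$ together with an open collar, with its standard smooth structure, and let $h\colon U\to W$ be the inclusion.
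The double of $\Theta$ is a homotopy sphere, hence is homeomorphic to $S^4$.
Therefore
\begin{equation}\label{eq_X}
X\cong\bigl(W\setminus\Int h(Q)\bigr)\cup-\Theta.
\end{equation}

Use \cref{thm_quinn} to make $h$ smooth near a point of $P$, and then precompose with a smooth isotopy to make it smooth near $P$.
By \cref{lem_tower}, we can also make $h$ smooth near a standard tower $T_i\subset H_i$ of height four, for each $i$.
Let $T_i'$ be given by \cref{prop_exchange}.
By part (ii) of that proposition,
\[
X_0\coloneqq W\setminus\Int h\Bigl(P\cup\bigcup_iT_i'\Bigr)\cong W\setminus\Int h\Bigl(P\cup\bigcup_iT_i\Bigr).
\]
The right hand side is smooth, so $X_0$ is smoothable.

Shrink each $H_i$ to a thin neighborhood $H_i'\subset T_i'$ of its core.
This changes $h(Q)$ by an ambient isotopy, so \eqref{eq_X} holds for $Q'=P\cup\bigcup_iH_i'$ too.
Let $Z_i$ be the closure of $T_i'\setminus H_i'$.
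Then $X\cong X_0\cup Z$, where
\[
Z=-\Theta\cup\bigcup_iZ_i.
\]
Each $Z_i$ is attached to $-\Theta$ along a solid torus, whose core is a meridian of the core of $H_i$.
By \cref{prop_exchange}(i) and \cref{lem_wedge}, $Z_i$ is homotopy equivalent to a wedge of circles in which this meridian is one of the circles.
Since $\Theta$ is contractible, $Z$ is homotopy equivalent to the wedge of all the other circles.
\end{proof}

Let $\Bbbk$ be $\Z$ or $\Q$.
Following Daemi, Lidman, Vela-Vick and Wong~\cite{DLVW22}, a smooth $\Bbbk$-homology cobordism is \emph{ribbon over $Y_0$} if it is built from $Y_0\times[0,1]$ with $1$-handles and $2$-handles.
We call a topological one \emph{cellular over $Y_0$} if it is built from $Y_0$, up to homotopy equivalence relative to $Y_0$, with finitely many $1$-cells and $2$-cells.
As in \cref{lem_hr}, in both cases $\pi_1(Y_0)$ injects into the fundamental group of the cobordism, and the group of the other end surjects onto it.

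\begin{cor}\label{cor_cobordism}
Let $X$ be a topological $\Bbbk$-homology cobordism between closed connected $3$-manifolds $Y_0$ and $Y_1$.
Then $X$ splits along a closed connected $3$-manifold into two $\Bbbk$-homology cobordisms, one smooth and ribbon over $Y_0$, and the other cellular over $Y_1$.
\end{cor}

\begin{proof}
Let $Z$ be as in \cref{thm_manifold}.
We regard $X_0=X\setminus\Int Z$ as a smooth cobordism from $Y_0$ to $Y_1\sqcup\partial Z$.
With coefficients in $\Bbbk$, duality and excision give
\[
H_i(X_0,Y_0)\cong H^{4-i}(X,Y_1\sqcup Z).
\]
This group vanishes for $i\leq1$, because $H^*(X,Y_1)=0$ and $H^j(Z)=0$ for $j\geq2$.

In particular $X_0$ is connected, so it has a handle decomposition relative to $Y_0$ with only $1$-, $2$- and $3$-handles.
The boundary map from $2$-handles to $1$-handles is surjective over $\Bbbk$.
After sliding $2$-handles, its matrix has the form $(M\mid0)$, with $M$ square and invertible over $\Bbbk$.

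Let $X'$ be the union of a collar of $Y_0$, the $1$-handles, and the $2$-handles that correspond to the columns of $M$.
Then $X'$ is a $\Bbbk$-homology cobordism that is ribbon over $Y_0$.
By excision, $X''=\ol{X\setminus X'}$ is a $\Bbbk$-homology cobordism as well.
Turning the remaining handles upside down, we see that $X''$ is obtained from the disjoint union of $Y_1\times[0,1]$ and $Z$ by attaching $1$-handles and $2$-handles.
One of these $1$-handles connects the two pieces, and $Z$ is homotopy equivalent to a wedge of circles.
So $X''$ is cellular over $Y_1$.
\end{proof}

\end{document}
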